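\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{remark}[thm]{Remark}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\def\ls{\lesssim}
\def\p{\partial}
\def\ep{\varepsilon}
\def\sg{\mathbb D}
\def\ba{\mathbf a}
\def\bd{\mathbf d}
\def\bc{\mathbf c}
\def\dm{\underline\delta}
\def\Xin{X_{\rm in}}

\title{Stable blow-up of three-dimensional viscous surface waves without surface tension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A horizontally periodic layer of viscous incompressible fluid moves under gravity in three dimensions, with no surface tension and no other force. Guo and Tice showed that it returns to rest if the initial disturbance is small in a high Sobolev norm. We show that without this smallness viscosity does not keep the flow regular. There is an open set of smooth data, subject to no symmetry and of arbitrarily small amplitude and energy, whose solutions blow up at a finite time $T$. The vorticity and the pressure grow like $(T-t)^{-1}$, and the curvature of the surface like $(T-t)^{-2}$. The surface never touches itself, and it ends in a cusp confined to an arbitrarily small ball. The proof combines: (1) estimates for the Stokes system that are uniform as a crevice closes; (2) a bound on the fluid acceleration up to the singular time; (3) a high-order estimate that gains from the shrinking length scale; (4) two exact properties of the problem linearized about a closing parabolic cylinder.
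\end{abstract}

\section{Introduction}

\subsection{Presentation of the problem}

\subsubsection{Formulation of the equations in Eulerian coordinates}

Let $\Sigma=(L_1\mathbb T)\times(L_2\mathbb T)$, and write points of $\Sigma\times\mathbb R$ as $x=(x_1,y,x_3)$. The fluid fills the region $\Omega(t)$ between the bottom $\Sigma_b=\{x_3=-b\}$ and an embedded surface $\Gamma(t)$. Its velocity and pressure solve
\begin{equation}\label{NS}
\begin{cases}
\p_tu+u\cdot\nabla u=\dv S(u,p)-ge_3,\qquad \dv u=0&\text{in }\Omega(t),\\
S(u,p)\nu=0,\qquad \Gamma(t)\text{ moves with velocity }u&\text{on }\Gamma(t),\\
u=0&\text{on }\Sigma_b .
\end{cases}
\end{equation}
Here $S(u,p)=\sg u-pI$, $\sg u=\nabla u+\nabla u^T$, and $\nu$ is the outer normal. The viscosity has been scaled to one. When $\Gamma(t)$ is a graph, \eqref{NS} is the periodic problem of Guo and Tice \cite{GT}, whose pressure is $p+gx_3$. A \emph{smooth datum} is a $C^\infty$ pair $(\Gamma_0,u_0)$ satisfying the compatibility conditions of all orders. It launches a unique maximal smooth solution (Appendix \ref{app}).

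\subsubsection{Earlier work}

Local solutions were constructed by Beale \cite{Be} and Solonnikov \cite{So}; see also \cite{Ab,Wu}. Small data give global solutions \cite{Sy,TT}. Their decay was proved by Hataya \cite{Ha} in the periodic case and by Guo and Tice \cite{GT} in both the periodic and the infinite case. Wang \cite{Wa} removed the low-frequency assumption of \cite{GT}. These results leave open whether viscosity alone keeps a general solution regular.

It is known that the surface can run into itself \cite{CCFGG,CS}. In such a splash the velocity and the curvature stay smooth, and only embeddedness is lost. A spherical cavity can also collapse to a point under exact radial symmetry \cite{Za}; for inviscid cavities see \cite{LY}. In the absence of a boundary, blow-up driven by a smooth external force was announced by OpenAI in 2026; see \cite{LR}.

Cusps on viscous surfaces are familiar from experiments and from explicit solutions of the planar Stokes equations \cite{JM,EF,BEF}. The work closest to ours is that of Howison and Richardson \cite{HR}. They found polynomial conformal maps describing a planar drop without inertia that is drained by a point sink and forms a cusp in finite time. Such solutions rest on conservation laws of planar Stokes flow \cite{CHK,CrS}, which fail once inertia or a third dimension is present. We know of no earlier open set of smooth three-dimensional data for which the velocity gradient in \eqref{NS} blows up.

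\subsection{Main result}

\begin{thm}\label{main}
Let $b,L_1,L_2,g,\ep>0$. There is a nonempty set of smooth data, open in the $C^\infty$ topology, with the following properties. Each $\Gamma_0$ is a graph $x_3=\eta_0(x_1,y)$, and $\|\eta_0\|_{L^\infty}+\|u_0\|_{L^\infty}+\|u_0\|_{H^1}<\ep$. The solution of \eqref{NS} has a finite lifespan $T$, and:
\begin{enumerate}
\item The velocity is bounded on $[0,T)$, while as $t\to T$
\[
\|\nabla u\|_{L^\infty}\approx\|\curl u\|_{L^\infty}\approx\|p\|_{L^\infty}\approx\frac1{T-t},\qquad \|\mathrm{II}\|_{L^\infty}\approx\frac1{(T-t)^2},
\]
where $\mathrm{II}$ is the second fundamental form of $\Gamma(t)$.
\item $\Gamma(t)$ converges uniformly to a surface $\Gamma(T)$ without self-contact. There is a nonempty compact set $\mathcal S\subset\Gamma(T)$, of diameter less than $\ep$, away from which $\nabla u$, $p$ and $\mathrm{II}$ remain bounded.
\item At each $x_*\in\mathcal S$, the section of $\Gamma(T)$ by the plane of constant $y$ is an ordinary cusp
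\[
\xi\mapsto x_*+\xi^2\ba_*+c_*\xi^3e_1+O(|\xi|^{3+\alpha}),\qquad \ba_*\cdot e_3=1,\quad c_*>0,\quad\alpha>0 .
\]
There are points $x(t)\to x_*$ and numbers $\delta(t)\approx T-t$ such that $\delta(t)^{-2}(\Gamma(t)-x(t))$ converges locally in $C^2$ to a parabolic cylinder.
\end{enumerate}
\end{thm}

\begin{remark}
The initial surface contains a shallow but narrow crevice, so its slope is large. Thus the smallness assumed in \cite{GT} cannot be weakened to smallness of the amplitude and the physical energy.
\end{remark}

\begin{remark}
The singular set is localized in all three directions, but we do not prove that it is a single point. The singularity sits on the free surface, so the theorem does not bear on interior regularity for the Navier--Stokes equations.
\end{remark}

The proof is completed in Section \ref{sec_proof}. Its main steps are as follows.

\medskip\noindent{\bf The profile}

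Outside the cylinder $x_1=2\delta\xi$, $x_3=\xi^2$ there are explicit Stokes flows with zero traction and boundary velocity $K\xi$, for any $K\in\mathbb R^3$. They carry parabolic cylinders to parabolic cylinders, and the opening obeys $2\dot\delta=K_1$. If $K_1<0$ the opening vanishes in finite time. The length scale at the tip is $\delta^2$ and the velocity scale is $\delta$, so the local Reynolds number is $\delta^3$.

\medskip\noindent{\bf Inertia as a force}

We read \eqref{NS} at each time as a Stokes system forced by gravity and by the acceleration $f$. Near the bottom edge of the crevice, $u$ is one of the explicit flows plus a milder remainder, uniformly in $\delta$. An energy estimate shows that $f$ hardly changes in $L^{7/2}$ before the singular time. This fixes the sign of $K_1$.

\medskip\noindent{\bf Two tiers of estimates}

As in \cite{GT}, we couple a high-order bound to a low-order one. The high-order bound says that the surface is regular at its own local scale. It holds because the local scale shrinks faster than the flow compresses the surface, which is a gain for every derivative taken. The low-order bound says that the surface is close to a cubic polynomial at all larger scales. It keeps the two walls of the crevice apart.

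\medskip\noindent{\bf Linear stability}

The low-order bound comes from two facts about the linearized problem. First, it commutes with translations along the edge, so it creates no short waves in that direction. The surface therefore becomes asymptotically cylindrical. Second, for cylindrical perturbations the normal displacement times the area element has a real analytic time derivative, so no short waves are created across the edge either. The second fact is a local, linearized form of the conservation laws in \cite{CHK}.

\subsection{Comparison to the case with surface tension}

At the tip, a capillary stress would have size $\delta^{-2}$, against $\delta^{-1}$ for the viscous stress. Our profile therefore cannot survive surface tension, and in the solutions of \cite{HR} any positive surface tension suppresses the cusp. Splashes, by contrast, persist \cite{GG}.

\subsection{Definitions and terminology}

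We fix $q=7/2$. The flow map is $\Phi_t$, a dot over a field is the material derivative, and $f=\dot u$. The parameters $r_0,\sigma,\theta,c_0,\alpha,s,M,\delta_0$ introduced below are chosen in that order. Constants, including those implicit in $\ls$, $\approx$ and $O(\cdot)$, never depend on $M$, $\delta_0$ or $t$. Dependence on $s$ is displayed where it matters. The letter $\epsilon$ is an arbitrarily small positive exponent, on which constants may depend. We always take $\delta_0$ as small as needed.

\section{Preliminaries for the a priori estimates}

\subsection{The data and the bootstrap assumptions}

Take $r_0>0$ small. Choose smooth functions $h_*,e_*$ such that $h_*(\xi)-\xi$ and $e_*$ have period $L_1$ and $0\le e_*\le5r_0^2$. Require $(h_*,e_*)=(0,\xi^2)$ for $|\xi|\le2r_0$, and $h_*'>0$ on the rest of the period. The surface $(h_*(\xi),y,e_*(\xi))$ bounds a layer $\Omega_*$ with a vertical slit. Functions on $\Omega_*$ may have different values on the two faces of the slit.

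Let $\sigma(y)$ be smooth with values in $[1,2]$, with minimum $1$, and equal to $2$ outside an interval of length $\ep/4$. Let $\chi$ be a cutoff equal to $1$ for $|\xi|\le3r_0$ and to $0$ for $|\xi|\ge4r_0$. We open the slit by setting
\begin{equation}\label{Xin}
\Xin(\xi,y)=\big(h_*(\xi)+\chi(\xi)[2\delta_0\sigma(y)\xi+c_0\xi^3],\ y,\ e_*(\xi)\big).
\end{equation}
For small $c_0,\delta_0>0$ this surface is a smooth graph.

By the Morse lemma, a nearby surface has, near the bottom of its crevice, a unique \emph{fold parametrization}
\begin{equation}\label{fold}
X(\xi,y)=\big(h(\xi,y),\ y,\ e(y)+\xi^2\big),\qquad \delta(y):=\tfrac12h_\xi(0,y)>0 .
\end{equation}
We call the curve $X(0,\cdot)$ the \emph{edge} and $\delta$ the \emph{opening}. Give $\xi$ weight one and $y-y_0$ weight two, and put $Q_r(y_0)=\{|\xi|\le r,\ |y-y_0|\le r^2\}$. A \emph{cubic} is a vector polynomial of weight at most three. Let $P_{y_0}$ be the Taylor cubic of $X$ at $(0,y_0)$. Its terms of weight at most two are
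\[
X^{y_0}(\xi,y)=X(0,y_0)+2\delta(y_0)\xi e_1+\xi^2\ba(y_0)+(y-y_0)\bd(y_0),
\]
and they parametrize a parabolic cylinder. For $x=(x_1,y,x_3)\in\overline\Omega$ put
\[
\rho(x)=\delta(y)+|x-X(0,y)|^{1/2}.
\]
On the surface, $\rho\approx\delta+|\xi|$. The local length scale is $\rho^2$, and a \emph{scaled} norm is one computed after dilating lengths by $\rho^{-2}$. The \emph{cell} at $x$ is the component of $\overline\Omega\cap B(x,c_1\rho(x)^2)$ containing $x$. Here $c_1$ is a small constant depending on $\Omega_*$.

Let $s=m+2-1/q$ with $m$ a large integer. Let $\theta>0$ be small, and let $f_*$ be the field given by Lemma \ref{fstar}. We consider smooth data with three properties.
\begin{itemize}
\item[(I1)] $\Gamma_0$ has a parametrization at distance less than $\delta_0^{10}$ from $\Xin$ in $C^{m+6}$.
\item[(I2)] $\|f(0)-f_*\|_{L^q}<\frac12\theta^{3/2}$ and $\|\nabla f(0)\|_{L^2}<\delta_0^{-1/100}$.
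\item[(I3)] There are finitely many boundary charts $Y_0$ on the unit half-ball, each of size comparable to $\rho^2$, whose restrictions to the half-ball of radius $\frac12$ cover $\Gamma_0$. The maps $\rho^{-2}(Y_0-Y_0(0))$ are uniformly bi-Lipschitz and bounded in $W^{2,q}$. For tangential derivatives $\bar\p^\beta$ with $1\le|\beta|\le m$,
\[
\rho^{-2}\|\bar\p^\beta Y_0\|_{W^{2,q}}+\rho^{-1}\|\bar\p^\beta(u_0\circ Y_0)\|_{W^{2-2/q,q}}<C_m .
\]
\end{itemize}
These conditions are open. We construct data satisfying them in Section \ref{sec_proof}. Until then we put $\ep_0=\delta_0^\alpha$ and assume that the solution is smooth and obeys the following on an interval starting at $t=0$.
\begin{itemize}
\item[(B1)] $t\le\ep_0$, $\ |\Phi_t-\mathrm{id}|\le\ep_0$, and $\|f-f_*\|_{L^q(\Omega(t))}\le\theta^{3/2}$.
\item[(B2)] The part of $\Gamma(t)$ issued from $|\xi|\le\frac32r_0$ has the form \eqref{fold}, and
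\[
|X-P_{y_0}|\le\ep_0r^{3+\alpha}\quad\text{on }Q_r(y_0)\quad\text{whenever }\delta(y_0)\le r\le r_0 .
\]
\item[(B3)] For each $x\in\Gamma(t)$, the sheet of $\Gamma(t)$ through $x$, dilated by $\rho(x)^{-2}$, is the graph over the tangent disc of radius $2c_1$ of a function $\eta_x$ with $\|\eta_x\|_{W^{s,q}}\le M$.
\end{itemize}

\subsection{Geometry of the surface}

\begin{lem}\label{geom}
Let $k\le\alpha s/4$.
\begin{itemize}
\item[(a)] The coefficients of $P_y$ are within $C\ep_0$ of those of $(c_0\xi^3,y,\xi^2)$. If $\delta(y)+|y-y'|^{1/2}\le r\le r_0$, then $|X-X^y|\ls r^3$ on $Q_r(y)$ and
\[
|\delta(y)-\delta(y')|\ls\ep_0r^2,\qquad|\ba(y)-\ba(y')|+|\bd(y)-\bd(y')|\ls r .
\]
\item[(b)] Near $X(\xi,y)$ the dilated surface is within $\ep_0^{1/2}\rho$ of the dilated image of $P_y$ in $C^k$, and so within $C\rho$ of the dilated cylinder $X^y$. Away from $|\xi|\le r_0/2$ it is within $\ep_0^{1/2}$ of the image of $\Xin$. Also $\|\eta_x\|_{W^{s-1,q}}\le C_s$.
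\item[(c)] We have $|X_\xi-2\delta e_1-2\xi\ba(y)|\ls\rho^2$ and $|X_y-\bd(y)|\ls\rho$. On $Q_{C\delta}(y_0)$, with $\delta=\delta(y_0)$, we have $|\p_\xi^i\p_y^j(X-X^{y_0})|\le C_{ij}\delta^{3-i-2j}$ for $i+j\le k-3$.
\item[(d)] For $0\le\xi\le r_0$ we have $h(\xi,y)-h(-\xi,y)\ge\delta(y)\xi+c_0\xi^3$.
\end{itemize}
\end{lem}

\begin{proof}
By (I1) and (B1), $|X-\Xin|\ls\ep_0$. With (B2) for $r=r_0$ this locates the coefficients of $P_y$. On a common box of radius $r\approx\delta(y)+\delta(y')+|y-y'|^{1/2}$, the cubics $P_y$ and $P_{y'}$ differ by $O(\ep_0r^{3+\alpha})$. Comparing coefficients gives first $\delta(y')\le2\delta(y)+|y-y'|$ and then (a). In particular $\rho$ is comparable to a constant on each cell.

After dilation, $P_y$ is an immersion with uniform bounds near the given point, and $\Gamma$ is within $C\ep_0\rho^{1+\alpha}$ of it. Interpolation with (B3) bounds the $C^k$ distance by $C(M,s)(\ep_0\rho^{1+\alpha})^{1-\alpha/3}$, which is at most $\ep_0^{1/2}\rho$. It also makes the $W^{s-1,q}$ distance less than one. Away from the edge we use (B1) in place of (B2). This proves (b).

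On $Q_{C\delta}(y_0)$, after scaling, the Morse lemma depends on the surface in a Lipschitz way with a loss of at most three derivatives. This gives the last claim of (c). For $|\xi|\ge\delta$, the vector $e_1$ is uniformly transversal to $\Gamma$. The tangent vectors $X_\xi,X_y$ are then determined by their last two components, which are explicit, and (b) gives the rest of (c). Finally, (d) follows from (B2) if $\xi\ge\delta$ and from (c) if $\xi\le\delta$.
\end{proof}

\subsection{Stokes flow outside a parabolic cylinder}

Consider a cylinder $\mathbf x+\xi\mathbf b+\xi^2\ba+y\bd$, with $\ba$ near $e_3$ and $\bd$ near $e_2$. Its opening is $\delta=\frac12\det(\mathbf b,\bd,\ba)$, which we assume nonnegative. The opening is unchanged by the substitutions
\begin{equation}\label{subst}
(\xi,y)\mapsto(\xi+\lambda_1,\ y+\lambda_2\xi+\lambda_3).
\end{equation}
If $\delta=0$ the cylinder is a slit. Identify $\bd^\perp$ with $\mathbb C$ so that $\ba$ projects to a number $a>0$ and $e_1$ projects into the upper half-plane. The cross section is then traced by
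\[
w(\xi)=z_0+a(\xi-\zeta_0)^2,\qquad -\im\zeta_0\approx\delta ,
\]
and $z=w(\zeta)$ maps the upper half-plane conformally onto its exterior.

We use the classical complex form of the planar Stokes equations \cite{Mu}. A planar field $v$, written as a complex number, solves the homogeneous system with pressure $\pi$ exactly when $\p_zv$ is imaginary and $\p_zv-\pi/2$ is holomorphic. Let $\mathcal P$ be a primitive of the latter function, and let $\mathcal A=\mathcal P-v$. Then
\begin{equation}\label{airy}
\p_z\mathcal A=\re\mathcal P_z,\qquad S(v,\pi)n=-\pi n+2\bar n\,\p_{\bar z}v=-2i\,\p_\tau\mathcal A
\end{equation}
along any curve with unit tangent $\tau$ and normal $n=-i\tau$. Regard $\mathcal P$ and $\mathcal A$ as functions of $\zeta$, and put
\[
G_1=\overline{w'(\bar\zeta)}\,\mathcal P,\qquad \overline{G_2}=\overline{w'}\,(2\mathcal A-\mathcal P)-\big(w(\zeta)-w(\bar\zeta)\big)\overline{\mathcal P_\zeta}.
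\]
The function $G_1$ is holomorphic. So is $G_2$, since \eqref{airy} gives $\p_\zeta\overline{G_2}=0$. Suppose $(v,\pi)\in H^1\times L^2$ up to the boundary. Then $\mathcal P,\mathcal A\in H^1$, and by Cauchy's estimate $(\im\zeta)\mathcal P_\zeta\to0$ in $L^2_{\rm loc}$ on horizontal lines approaching the real axis. Hence
\begin{equation}\label{reflect}
G_1+\overline{G_2}=2\overline{w'}\mathcal A\quad\text{on the real axis, in the sense of }L^2_{\rm loc}\text{ boundary values}.
\end{equation}

Let $K\in\mathbb R^3$ have components $k\in\mathbb C$ across the axis and $k_\parallel$ along it. The \emph{model flow} with coefficient $K$ is
\begin{equation}\label{model}
v=k\re\zeta-\bar k\,\frac{w(\zeta)-w(\bar\zeta)}{2\overline{w'(\zeta)}},\qquad v_\parallel=k_\parallel\re\zeta,\qquad\pi=-2\re\frac{k}{w'(\zeta)} .
\end{equation}
Here $\p_zv=i\im(k/w')$ and $\mathcal P=k\zeta$, so $\mathcal A=0$ on the boundary. The function $v_\parallel$ is harmonic with zero normal derivative. Thus \eqref{model} is a traction-free Stokes flow with boundary velocity $K\xi$. Its velocity gradient and pressure are $O(|K|/\rho)$. It extends analytically a distance comparable to $\rho^2$ beyond each sheet, and it depends smoothly on the cylinder in scaled norms. We write $(u^y,p^y)[K]$ for the model flow outside $X^y$.

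\section{Elliptic estimates}

Time is fixed in this section. Up to and including Corollary \ref{vel}, constants depend only on $\Omega_*$ and on the exponents.

\subsection{Functional setting}

For $100\delta(y_0)^2\le R\le r_0^2/4$, let $D_R=D_R(y_0)$ be the intersection of $\Omega$ with the cube of half-side $R$ centered at $X(0,y_0)$. We use the same notation outside a parabolic cylinder, with no upper bound on $R$. By Lemma \ref{geom}, from each point of $D_R$ a cone of fixed aperture leads downward and away from the crevice inside the fluid. It follows that $D_R$, and likewise $\Omega$, is a John domain with a uniform constant. The inequalities in (A2) of Appendix \ref{app} therefore hold uniformly.

We consider weak solutions of
\begin{equation}\label{weak}
\int_\Omega S(v,\pi):\nabla\phi=\Lambda(\phi),\qquad\dv v=H,
\end{equation}
where the test fields need not vanish on $\Gamma$. Put
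\[
E(v,\pi;R)=\|\nabla v\|_{L^2(D_R)}+\|\pi\|_{L^2(D_R)},\qquad\mathcal D(R)=\|H\|_{L^2(D_R)}+\sup\Lambda(\phi).
\]
The supremum is over $\phi$ vanishing on $\p D_R\setminus\Gamma$ with $\|\nabla\phi\|_{L^2}\le1$. Every function in $L^2(D_R)$ is the divergence of such a field, with a uniform bound, since its mean can be sent out through $\Gamma$. Hence $\|\pi\|_{L^2(D_R)}\ls\|\nabla v\|_{L^2(D_R)}+\mathcal D(R)$. Now test with $v$ times a squared cutoff, use Korn's inequality, and absorb the pressure term by iteration over radii as in \cite{GM}. This gives the Caccioppoli inequality
\begin{equation}\label{cacc}
E(v,\pi;R)\ls R^{-1}\|v\|_{L^2(D_{2R})}+\mathcal D(2R).
\end{equation}
Away from the edge the usual version of this bound holds for $\nabla v$.

\begin{lem}\label{liouville}
Let $(v,\pi)$ solve \eqref{weak} with zero data outside a parabolic cylinder with $\delta\ge0$. Suppose $E(v,\pi;R)\ls R^{1/2+\gamma}$ for large $R$, with $\gamma<1$. Then $(v,\pi)$ is a model flow plus a constant velocity.
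\end{lem}

\begin{proof}
Let $\p_\parallel$ be the axial derivative. Applying \eqref{cacc} to difference quotients gives $E(\p_\parallel^jv,\p_\parallel^j\pi;R)\ls R^{1/2+\gamma-j}$. The case $j=2$ shows that $\nabla\p_\parallel v$ and $\p_\parallel\pi$ are constant along the axis. Their norms on $D_R$ are $o(R^{1/2})$, so they vanish. Then $\p_\parallel v$ is constant, and the growth bound makes it zero.

The axial component of $v$ is harmonic in $\zeta$, has zero Neumann data and is $O(|\zeta|^{2\gamma})$. So it is affine in $\re\zeta$. For the planar part we may take $\mathcal A=0$ on the real axis. This is also true if $\delta=0$, because an $H^{1/2}$ trace cannot jump. By \eqref{reflect}, $G_1$ extends to an entire function of polynomial growth, hence to a polynomial. The only possible pole of $\mathcal P$ is $\bar\zeta_0$, which lies in the closed upper half-plane, where $\mathcal P\in H^1_{\rm loc}$. So $\mathcal P$ is a polynomial, of degree at most one by the growth bound. After subtracting a model flow and a constant, $\mathcal P=0$. Then $\mathcal A$ is antiholomorphic with zero boundary values, and it vanishes.
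\end{proof}

\subsection{Expansion at the edge}

Cover the region near the edge by cells with bounded overlap. Let $y_i$ be the second coordinates of their centers, and let $\chi_i$ be a subordinate partition of unity. Set $\mathcal U[K]=\sum\chi_i\,(u^{y_i},p^{y_i})[K]$. By Lemma \ref{geom}, after dilation the cylinders of neighboring cells differ from each other and from $\Gamma$ by $O(\rho)$. So $\mathcal U[K]$ solves the Stokes system with force $O(|K|\rho^{-2})$, and with divergence and traction $O(|K|)$. By the Sobolev and trace inequalities its data satisfy
\begin{equation}\label{Udata}
\mathcal D(R)\ls|K|R^{3/2},\qquad\text{while}\qquad E(\mathcal U[K];R)\approx|K|R .
\end{equation}
Outside an exact cylinder, $\mathcal U[K]$ denotes the model flow.

\begin{prop}\label{camp}
Let $\gamma\in(0,1)$ with $\gamma\ne\frac12$, and let $(v,\pi)$ solve \eqref{weak} in $D_{R_1}$. Suppose $E(v,\pi;R_1)\le R_1^{1/2+\gamma}$, and $\mathcal D(R)\le R^{1/2+\gamma}$ for $100\delta^2\le R\le R_1$. Then there is $K$, equal to zero if $\gamma<\frac12$, such that $|K|\ls R_1^{\gamma-1/2}$ and
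\[
E\big((v,\pi)-\mathcal U[K];R\big)\ls R^{1/2+\gamma}\qquad\text{for }100\delta^2\le R\le R_1 .
\]
\end{prop}

\begin{proof}
We use Simon's scaling argument \cite{Si}. Suppose $\gamma>\frac12$. Let $K(R)$ minimize $E((v,\pi)-\mathcal U[K];R)$, and let $\Theta$ be the largest value of $R^{-1/2-\gamma}$ times this minimum. By \eqref{Udata},
\begin{equation}\label{tele}
|K(R')-K(R)|\ls\Theta R^{\gamma-1/2}\qquad\text{for }R\le R'\le2R .
\end{equation}
Summing over dyadic radii, we see that it suffices to bound $\Theta$.

Suppose $\Theta_n\to\infty$ along a sequence of domains and solutions, the maximum being attained at $R_n$. Then $R_n/R_{1,n}\to0$. Subtract $\mathcal U[K(R_n)]$, dilate $R_n$ to one, and normalize so that $E=1$ on $D_1$. By \eqref{tele} the new pairs satisfy $E(R)\ls R^{1/2+\gamma}$ for $R\ge1$. By \eqref{Udata} and $\gamma<1$, their data tend to zero on bounded sets.

Along a subsequence the domains converge to the exterior of a parabolic cylinder. The convergence is locally $C^1$, except at the edge when the limit is a slit. Test fields vanishing near that line are dense in $H^1$. So, modulo constants, the pairs converge weakly to a solution with zero data, which is a model flow by Lemma \ref{liouville}.

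Subtract the corresponding $\mathcal U[K]$. The velocities now tend to zero in $L^2(D_2)$, by interior compactness and the uniform $L^6$ bound. Then \eqref{cacc} gives $E\to0$ on $D_1$, contradicting the minimality of $K(R_n)$.

If $\gamma<\frac12$ we argue in the same way with $K=0$. The limit then has $E(R)=o(R)$ and is trivial.
\end{proof}

\begin{cor}\label{vel}
Suppose $\dv S(u,p)=F$ and $\dv u=0$, with $S\nu=0$ on $\Gamma$, $u=0$ on $\Sigma_b$, and $\|F\|_{L^q}\le1$. Put $U=u\circ X$ and $K(y)=U_\xi(0,y)$. Then $|u|+|K|\ls1$. On each cell, $\nabla u$ and $p$ are $O(1/\rho)$ in the scaled $W^{1,q}$ norm, and in particular pointwise. At points near the edge with second coordinate $y$,
\begin{equation}\label{point}
|\nabla u-\nabla u^y[K(y)]|+|p-p^y[K(y)]|\ls\rho^{-\epsilon}.
\end{equation}
If $\delta(y_0)\le r\le r_0/4$, then on $Q_r(y_0)$
\begin{equation}\label{Uexp}
U_\xi=K(y_0)+O(r^{1-\epsilon}),\qquad U=U(0,y_0)+K(y_0)\xi+O(r^{2-\epsilon}).
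\end{equation}
\end{cor}

\begin{proof}
The energy estimate bounds $\|\nabla u\|_{L^2}+\|p\|_{L^2}$. Also $\mathcal D(R)\ls\|F\|_{L^{6/5}(D_R)}\ls R^{3/2}$. Proposition \ref{camp} with $\gamma=1-\epsilon/2$ gives a vector $\tilde K(y)$. With it, the left side of \eqref{point} has quadratic mean $O(\rho^{-\epsilon})$ on the cell at the given point.

The traction of $(u^y,p^y)[\tilde K]$ on $\Gamma$ is $O(1)$ in the scaled $C^1$ norm, by Lemma \ref{geom}(b). The force contributes $\rho^{2-6/q}\ls1$. So the local estimate (A3) gives \eqref{point} with $\tilde K$, and the $W^{1,q}$ bound. At $X(0,y)$ this shows $|K-\tilde K|\ls\delta^{1-\epsilon}$, so $\tilde K$ can be replaced by $K$.

Comparing the expansions at $y$ and $y_0$ on a common $D_R$ with $R\approx r^2$ gives $|K(y)-K(y_0)|\ls r^{1-\epsilon}$. By \eqref{point} and Lemma \ref{geom}(c), $|U_\xi-K(y)|\ls\rho^{1-\epsilon}$ and $|U_y|\ls\rho^{-\epsilon}$. Integrating, and moving in $y$ only along $\xi=r$, we obtain \eqref{Uexp}.
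\end{proof}

\subsection{An acceleration that closes the crevice}

\begin{lem}\label{fstar}
For small $\theta>0$ there is a divergence-free field $f_*$ on $\Omega_*$, smooth up to each sheet of the boundary and vanishing near the edge and the bottom, with the following property. Extend it across each sheet as a smooth divergence-free field. If $c_0,\delta_0$ are small and $\|f-f_*\|_{L^q(\Omega)}\le\theta^{3/2}$, then the Stokes flow with $F=f+ge_3$ satisfies
\begin{equation}\label{Ksign}
|K(y)+2\theta e_1|\le\theta/10,\qquad|u|+\rho|\nabla u|\le C\theta ,
\end{equation}
with $C$ independent of $\theta$.
\end{lem}

\begin{proof}
All fields on $\Omega_*$ in this proof are planar. Take the model flow around the slit with $K=-2e_1$, and cut off its stream function and pressure away from the edge. The resulting traction on the two faces is smooth and vanishes near the edge. Cancel its tangential part by adding to the stream function terms $x_1^2a_\pm(x_3)$, cut off in $x_1$. Then cancel its normal part by changing the pressure. We obtain a traction-free pair $(u_*,p_*)$ with $F_*=\dv S(u_*,p_*)\in L^\infty$.

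Solve the Stokes problem in $\Omega$ with force $F_*$. As $c_0,\delta_0\to0$ the solutions converge weakly to $(u_*,p_*)$, by uniqueness in $\Omega_*$. The bound of Proposition \ref{camp} with $\gamma=\frac34$ passes to the limit. So the coefficients $K(y)$ tend to $-2e_1$, uniformly over $y$ and over the domains allowed by (B1)--(B3).

Next write $\theta F_*-ge_3=\nabla\pi+\nabla^\perp\psi$ in $L^2(\Omega_*)$, with $\pi=0$ on the upper boundary and $\psi=0$ on the bottom. This decomposition is conformally invariant. In the variable $\zeta=\sqrt z$ the boundary is flat near the tip and the decomposed one-form is bounded. Hence $\nabla_\zeta\pi$ and $\nabla_\zeta\psi$ lie in every $L^r$ with $r<\infty$. Since $q<4$, it follows that $\pi,\psi\in W^{1,q}(\Omega_*)$.

In this norm, approximate $\pi$ by a smooth $\pi_*$ vanishing near the upper boundary. Approximate $\psi$ by a smooth $\psi_*$ that is constant near the tip and zero near the bottom. With $f_*=\nabla^\perp\psi_*$ we can arrange
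\[
\|f_*+ge_3+\nabla\pi_*-\theta F_*\|_{L^q(\Omega)}\le\theta^2
\]
for small $c_0,\delta_0$. Adding $\nabla\pi_*$ to the force does not change the velocity. So $u$ is the velocity for a force $\theta F_*+O(\theta^{3/2})$, and Corollary \ref{vel} gives \eqref{Ksign}.
\end{proof}

By (B1), Corollary \ref{vel} and \eqref{Ksign} apply to our solution at every time.

\section{Evolution of the edge and of the acceleration}

\subsection{Motion over short times}

An \emph{edge path} is a solution of $y'(t)=U_2(0,y(t),t)$. We write $\delta(t)$ and $K(t)$ for values along a given edge path, and $\dm(t)=\min_y\delta(y,t)$. Given a starting time $t'$, define by integration along the path
\begin{gather*}
\lambda_1=\tfrac12\int_{t'}^t(K_3-e_yK_2),\qquad\lambda_2=\int_{t'}^tK_2,\qquad\lambda_3=\int_{t'}^t\lambda_1K_2,\\
W(\xi,t)=\int_{t'}^t\big[U|_{\xi=0}+(\xi+\lambda_1)K\big].
\end{gather*}
Note that $W$ is affine in $\xi$. Let $r_1\ll r_0$ be a fixed small radius.

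\begin{lem}\label{frozen}
Let $\tau=t-t'\ge0$ and $\tau+\delta(t)\ls r\le r_1$. For $|\xi|\ls r$ and $|y|\ls r^2$,
\begin{equation}\label{froz}
X\big(\xi+\lambda_1,\ y(t)+y+\lambda_2\xi+\lambda_3,\ t\big)=X\big(\xi,\ y(t')+y,\ t'\big)+W(\xi,t)+O(\tau r^{2-\epsilon}).
\end{equation}
Moreover
\begin{equation}\label{dlaw}
\delta(t')-\delta(t)=\vartheta\tau+O(r^{2-\epsilon}),\qquad0.9\,\theta\le\vartheta\le1.1\,\theta .
\end{equation}
Consequently $\delta(t')\approx\delta(t)+\tau$, $\ \dm(t')\approx\dm(t)+\tau$, and $t\ls\delta_0$.
\end{lem}

\begin{proof}
Assume first that $\delta\ls r$ on all of $[t',t]$. Let $(\xi,y)$ be the fold coordinates of a surface particle. Differentiating $\xi^2=x_3-e(y,t)$ gives $2\xi\dot\xi=U_3-e_yU_2-e_t$, and the right side must vanish at $\xi=0$. So on $Q_{Cr}(y(t))$ the expansions \eqref{Uexp} give
\[
\dot\xi=\dot\lambda_1+O(r^{1-\epsilon}),\qquad\dot y=y'(t)+K_2\xi+O(r^{2-\epsilon}),\qquad\dot x=U(0,y(t),t)+K\xi+O(r^{2-\epsilon}).
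\]
The particle therefore stays in such a box. Integrating, and using $|X_\xi|\ls r$ and $|X_y|\ls1$, we get \eqref{froz}.

In \eqref{froz} replace $X$ by its part of weight at most two on both sides, at a cost $O(r^3)$. Compare the openings of the two cylinders, which are invariant under \eqref{subst}. This gives $2\delta(t)=2\delta(t')+\int\det(K,\bd,\ba)+O(r^{2-\epsilon})$, and \eqref{Ksign} yields \eqref{dlaw}.

We know that $\tau$ and $\delta$ are $O(\ep_0)$. So we may apply \eqref{dlaw} on subintervals with $r=\tau+\max_{[t',t]}\delta$. It shows $\max\delta\ls\delta(t)+\tau$, which removes the extra assumption. The consequences follow because an edge path passes through every $(y,t)$.
\end{proof}

\subsection{The acceleration}

We differentiate the equation along particles, as Hoff \cite{Ho} did for compressible flow.

\begin{prop}\label{accel}
We have $\|f(t)\circ\Phi_t-f(0)\|_{L^q}\ls\delta_0^{1/7}$. Hence (B1) holds with strict inequalities.
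\end{prop}

\begin{proof}
Take $\epsilon=1/100$, and let $\|\cdot\|$ be the norm of $L^2(\Omega(t))$. Differentiate the identity $\int(f+ge_3)\cdot\phi+S(u,p):\nabla\phi=0$ with $\phi$ transported by the flow. For all $\phi$ vanishing on $\Sigma_b$ we get
\begin{equation}\label{feq}
\int\dot f\cdot\phi+\big(S(f,\dot p)+G\big):\nabla\phi=0,\qquad\dv f=\tr(\nabla u)^2,
\end{equation}
where $G=-(\nabla u)^2-(\nabla u^T)^2-S(u,p)\nabla u^T$. By Corollary \ref{vel},
\[
|G|+|\dv f|\ls\rho^{-2},\qquad|\dot G|\ls\rho^{-1}(|\nabla f|+|\dot p|)+\rho^{-3},\qquad|\dv\dot f|\ls\rho^{-1}|\nabla f|+\rho^{-3}.
\]
Direct integration gives $\|\rho^{-2}\|\ls\dm^{-\epsilon}$ and $\|\rho^{-1}\|_{L^2(D_R)}\ls R$.

Put $\Xi=\|\dot f\|+\dm^{-1}$. As a solution of \eqref{weak}, the pair $(f,\dot p)$ has $\mathcal D(R)\ls R\,\Xi$ and total energy $O(\Xi)$. Proposition \ref{camp} gives $E(f,\dot p;R)\ls R^{1-\epsilon/2}\Xi$. The region $\rho^2\approx R$ is covered by $O(1/R)$ sets $D_{CR}$. Summing over these sets and over dyadic $R\gtrsim\dm^2$, we find
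\begin{equation}\label{fweight}
\|\rho^{-1}\nabla f\|+\|\rho^{-1}\dot p\|\ls\dm^{-\epsilon}\,\Xi .
\end{equation}

Now take $\phi=\dot f$ in \eqref{feq}, and use $\nabla\dot f=(\nabla f)^{\textstyle\cdot}+\nabla f\nabla u$. With $\mathcal H=\int\frac14|\sg f|^2+G:\nabla f$ we obtain
\[
\mathcal H'+\|\dot f\|^2=\int\dot p\dv\dot f+\dot G:\nabla f-(\sg f+G):\nabla f\nabla u .
\]
Put $\mathcal Y=\|\nabla f\|+\dm^{-\epsilon}$. The right side is at most $C\mathcal Y$ times the left side of \eqref{fweight}. Therefore
\[
\mathcal H'+\tfrac12\|\dot f\|^2\ls\dm^{-2\epsilon}\mathcal Y^2+\dm^{-1-\epsilon}\mathcal Y .
\]
Korn's inequality gives $\mathcal Y^2\ls\mathcal H+C\dm^{-2\epsilon}$. Integrate, using (I2) and $\dm(t')\approx\dm(t)+t-t'$. Since $\int_0^t\dm^{-2\epsilon}$ is small, we conclude that
\[
\sup_{[0,t]}\|\nabla f\|^2+\int_0^t\|\dot f\|^2\ls\dm(t)^{-2\epsilon}.
\]

Split $[0,t]$ into intervals of length $O(d)$ on which $\dm\approx d$, with $d\ls\delta_0$ dyadic. On such an interval $f\circ\Phi$ changes by $O(d^{1/2-\epsilon})$ in $L^2$ and by $O(d^{-\epsilon})$ in $L^6$. So it changes by $O(d^{5/28-\epsilon})$ in $L^{7/2}$. Summing over $d$ proves the estimate. Together with (I2), $t\ls\delta_0$ and $|u|\ls1$, it improves (B1).
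\end{proof}

\subsection{Comparison with a moving cylinder}\label{sec_comp}

Let $\kappa>0$ and $r$ be small, and put $B=r^{-\kappa}$. Suppose that along an edge path
\begin{equation}\label{window}
r/B\ls\delta(t)\ls Br\qquad\text{for }t_1\le t\le t_2 .
\end{equation}
Taking $t'=t_1$ in the definition of $W$, define the moving cylinder
\[
X^0(\xi,y,t)=X^{y(t_1)}\big(\xi,\ y(t_1)+y,\ t_1\big)+W(\xi,t).
\]
Its axis $\bd$ is constant. Let $\Omega^0(t)$ be its exterior. Let $(u^0,p^0)$ be the model flow, plus a constant velocity, that equals $\p_tX^0$ on the boundary. Let $\Phi^0_t$ be its flow map from time $t_1$.

We pass to \emph{inner units}. Lengths and $y$ are measured in units of $r^2$; the quantities $t,\xi,\delta,\rho$ and the velocity in units of $r$; and the pressure in units of $1/r$. Positions and velocities are taken relative to the point $X^0(0,0,t)$. The force $f+ge_3$ then has $L^q$ norm $O(r^{3-6/q})=O(r^{9/7})$. We write $A\prec A'$ if $|A|\ls B^CA'$ with an exponent $C$ independent of $\kappa$. We take $\epsilon=\kappa/2$, so that factors $r^{-\epsilon}$ are absorbed by this notation.

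\begin{lem}\label{comp}
If $\kappa$ is small, then in inner units, for $|x|\le B^5$ and $t_1\le t\le t_2$:
\begin{itemize}
\item[(a)] $\Gamma(t)$ is a normal graph over $\p\Omega^0(t)$, whose height satisfies $\rho^{2j}\nabla^j\psi\prec r$ for $j\le\alpha s/4$. The exponent does not depend on $j$.
\item[(b)] $|u-u^0|+|\nabla u-\nabla u^0|+|p-p^0|\prec r$.
\item[(c)] $\Phi_t\circ\Phi_{t_1}^{-1}-\Phi^0_t\prec r$ in $C^1$.
\end{itemize}
\end{lem}

\begin{proof}
Apply Lemmas \ref{frozen} and \ref{geom}(a) at radius $B^3r$. For each $y$ in the ball, the coefficients of $X^y(\cdot,t)$ and $X^0(\cdot,t)$ differ by $\prec r$, after a substitution \eqref{subst}. By \eqref{Uexp}, also $K(y,t)-K(t)\prec r$. The openings are $\gtrsim1/B$. So the cylinders and the flows \eqref{model} depend on these coefficients with Lipschitz constants $B^C$. Now (a) follows from Lemma \ref{geom}(b), and (b) from \eqref{point}. For (c) use Gronwall's inequality, with $|\nabla^2u^0|\prec1$ and
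\begin{equation}\label{logB}
\int_{t_1}^{t_2}\|\nabla u^0\|_{L^\infty}\ls\int_{t_1}^{t_2}\frac{dt}{\delta(t)}\ls\log B .\qedhere
\end{equation}
\end{proof}

A normal graph defines a map $\Psi=\mathrm{id}+\tilde\chi\,\psi\,\nu^0$ from the exterior of the cylinder to the fluid. Here $\psi$ and the normal $\nu^0$ are extended constantly along normals. The cutoff $\tilde\chi$ is invariant along the axis and supported in a collar of width comparable to $\rho^2$. We call $\Psi$ the \emph{graph map}.

Suppose $X^0(\xi,y,t)+Z\in\Gamma(t)$ with $Z\prec r$. Then the normal component of $Z$ equals $\psi(X^0(\xi,y,t))$ up to an error $\prec r^2$. So, up to such an error, the quantity
\[
N=\det(X^0_\xi,\bd,Z)
\]
does not depend on how $\Gamma(t)$ is parametrized. A substitution \eqref{subst} puts $X^0$ in the form \eqref{fold}, with a function $h^0$ whose derivative $h^0_\xi$ is affine in $\xi$ and independent of $y$. In those parameters write $X-X^0=(\tilde h,0,\tilde e)$. Then $\tilde h,\tilde h_\xi,\tilde e\prec r$, and
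\begin{equation}\label{offset}
N=h^0_\xi(\xi)\,\tilde e(y)-2\xi\,\tilde h(\xi,y)+O(B^Cr^2),\qquad h^0_\xi(0)\gtrsim1/B .
\end{equation}

\section{Boundedness at high order}

\begin{prop}\label{high}
If $s$ is large and then $M$ is large, (B3) holds with $M/2$ in place of $M$.
\end{prop}

\begin{proof}
Fix $x\in\Gamma(t)$, and let $\rho=\rho(x,t)$. Since $|\dot\xi|\ls1$, Lemma \ref{frozen} shows that at an earlier time $t'$ the particle through $x$ has scale comparable to $\rho+t-t'$. Let $L$ be a large constant, independent of $s$. Put $t_0=t-L\rho$ if $t\ge2L\rho$, and $t_0=0$ otherwise. Below, $C$ is independent of $L$ and $s$, and $C_L$ is independent of $s$.

\emph{Step 1 -- Compression of the surface.} Suppose $t_0>0$, so that $\rho\ls\delta_0$. We claim that the differential at $x$ of the backward flow $\Gamma(t)\to\Gamma(t_0)$ has norm at most $CL$.

On $[t-\rho,t]$ the distortion is bounded, because $|\nabla u|\ls1/\rho$ along the particle. On $[t_0,t-\rho]$, Lemma \ref{comp} applies with $r=\rho$, so it suffices to consider the moving cylinder. Its backward flow fixes $\bd$ and changes $X^0_\xi$ by $O(L\rho)$, while $|X^0_\xi\times\bd|\gtrsim\rho$. This proves the claim. It holds equally at the other points of the disc in (B3).

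\emph{Step 2 -- Tangential derivatives.} Rescale the Navier--Stokes equations parabolically, with unit of length $l=\epsilon_L\rho^2$ for a small constant $\epsilon_L$. Put $\lambda=l^2/\rho$, which is small. The interval $[t_0,t]$ now has length at most $2L/\lambda$. Near the particle, Corollary \ref{vel} and (B1) give
\begin{equation}\label{base}
\|\nabla u\|_{W^{1,q}}+\|p\|_{W^{1,q}}+\|f\|_{L^q}\le C_L\lambda .
\end{equation}

Choose a boundary chart $Y(\cdot,t_0)$ on the unit half-ball. If $t_0=0$, restrict a chart from (I3). If $t_0>0$, let $\eta$ be the local graph function at time $t_0$. Take $Y(a,t_0)=(a',a_3+\mathcal E\eta(a))$, where $\mathcal E:W^{2-1/q,q}\to W^{2,q}$ is an extension commuting with tangential derivatives.

Transport the chart by the flow, and put $V=u\circ Y=\p_tY$, $\Pi=p\circ Y$ and $A=(\nabla Y)^{-1}$. By \eqref{base} and Gronwall's inequality, $\nabla Y$ and $A$ are bounded by $C_L$ in $W^{1,q}$. For small $\epsilon_L$ the image of the chart stays in the cell of the particle. The equations read
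\[
\p_tV-\Delta_AV+\nabla_A\Pi=\text{const},\qquad\dv(JAV)=0,\qquad\Pi\nu-(\sg_AV)\nu=0\ \text{ on }a_3=0 .
\]
Here the subscript $A$ marks Eulerian derivatives written in the chart, $J=\det\nabla Y$, and $\nu$ is a smooth function of $\nabla Y$.

Take cutoffs $\chi_1,\dots,\chi_m$, equal to one on the half-ball of radius $\frac12$, with $\chi_{j-1}=1$ near the support of $\chi_j$. Let
\[
b_j(t')=\max_{|\beta|=j}\|\chi_j\bar\p^\beta Y(t')\|_{W^{2,q}} .
\]
Let $n_j(I)$ be the largest norm of $\chi_j\bar\p^\beta(V,\Pi)$, over $|\beta|=j$, in $W^{2,1}_q\times L^qW^{1,q}$ on a unit time interval $I$. We show by induction on $j$ that
\begin{equation}\label{bj}
\sup_{[t_0,t]}b_j\le C_Lb_j(t_0)+C_{L,j},\qquad n_j(I)\le\lambda\big(C_Lb_j(t_0)+C_{L,j}\big).
\end{equation}
For $j<m$ we have $b_j(t_0)\le C_{L,s}$, by Lemma \ref{geom}(b) or (I3). So at each step all lower orders are bounded independently of $M$.

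Apply $\chi_j\bar\p^\beta$ to the equations, multiplied by a cutoff in time that rises from zero to one just before $I$. On a unit interval $A$ varies by $O(C_L\lambda)$. So we may freeze it and use the maximal regularity estimate (A4), with a constant $C_L$. Difference quotients justify the computation. The source terms are of two kinds.

In terms of the first kind, all $j$ derivatives fall on one factor $Y$. Such a term is linear in the first or second derivatives of $\chi_j\bar\p^\beta Y$. Its coefficient does not depend on $j$ and is controlled by \eqref{base}. Since $W^{1,q}$ is an algebra, these terms contribute at most $C_L\lambda\sup b_j$.

All other terms contain at most $j-1$ tangential derivatives of each factor, or else a derivative of a cutoff. In the latter case we write $\bar\p^\beta=\bar\p\,\bar\p^{\beta'}$ and count the extra derivative in the norm of $\bar\p^{\beta'}(V,\Pi,Y)$. Each term has one factor from $(V,\Pi)$. So by induction they contribute at most $C_{L,j}\lambda$.

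The time regularity required in (A4) is obtained as follows. Since $\dv(JA)=0$, we may subtract a constant from $V$ in the divergence equation, making $V=O(C_L\lambda)$ near $I$. The source in that equation is a sum of first derivatives of products. Their time derivatives involve only $\p_t\bar\p^{\beta'}V$ with $|\beta'|<j$, and $\nabla\bar\p^{\beta'}V$ with $|\beta'|\le j$. Both are controlled in $L^q$ by induction. The latter bound also puts the coefficients in the boundary source in $L^\infty W^{1,q}\cap W^{1,q}_tL^q$. This space multiplies $L^qW^{1,q}\cap H^{1/2,q}_tL^q$.

We have shown $n_j(I)\le\lambda(C_L\sup b_j+C_{L,j})$, where $b_j$ in the supremum is weighted by the time cutoff. Since $\p_tY=V$, the quantity $b_j$ changes by at most $n_j(I)$ on $I$. The discrete Gronwall inequality over $O(L/\lambda)$ intervals gives \eqref{bj}.

The first interval needs a remark. If $t_0=0$ we omit the time cutoff and use (I3). If $t_0>0$ the cutoff rises before $t_0$. Since it is increasing, integration backward from $t_0$ bounds its product with $b_j$ by $b_j(t_0)$ plus the norm being estimated. That norm carries the small factor $C_L\lambda$ and is absorbed.

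\emph{Step 3 -- Conclusion.} Let $[\cdot]_s$ be the top-order seminorm of $W^{s,q}$, with lengths measured in units of $\rho^2$. If $t_0>0$, the local scale at time $t_0$ is comparable to $L^2\rho^2$. So (B3) gives $[\eta]_s\le M(C/L^2)^{s-1-2/q}$.

By \eqref{bj} with $j=m$ and the trace theorem, the boundary values of $Y(\cdot,t)$ have seminorm at most $C_LC^s[\eta]_s+C_{L,s}$. To recover $\eta_x$ we invert the tangential part of this parametrization. By Step 1 the inverse has differential at most $CL$. So the top-order seminorm is multiplied by at most $C_L(CL)^s$, and all other terms in the chain rule are bounded by $C_{L,s}$. The disc in (B3) is covered by $C_L$ such pieces. Therefore
\[
\|\eta_x\|_{W^{s,q}}\le C_L\,(C/L)^sM+C_{L,s}.
\]
If $t_0=0$, only the last term is present. Choose $L=2C$, then $s$ with $C_L2^{-s}\le\frac14$, and then $M\ge4C_{L,s}$.
\end{proof}

\section{Improvement at low order}

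The next two propositions share the following setting. We are given $t$, $y_0$ and $r\ge\delta(y_0,t)$, and we may assume that $r$ is small. We fix a large integer $J$, then a small $\kappa$ depending on $J$, and put $B=r^{-\kappa}$. Along the edge path through $(y_0,t)$ set
\[
t_1=\max(t-Br,0),\qquad t_2=\max(t-r/B,0).
\]
From $t_2$ to $t$, the error in \eqref{froz} is $O(r^{3+\kappa/2})$. Both expansions that we shall prove keep their form under \eqref{subst} and under the addition of $W$. So it suffices to prove them on $Q_{Cr}(y(t_2))$ at time $t_2$. If $t_2=0$, they follow from (I1). Otherwise $r\le\delta_0^{1/2}$ and \eqref{window} holds, and we use the inner units of Section \ref{sec_comp}. If $t_1>0$, then $\delta(t_1)\approx B$ in these units. If $t_1=0$, then $\delta_0\ls Br$.

We call a quantity \emph{negligible} if it is $O(rB^{C-cJ})$, with $c,C>0$ independent of $J$. For large $J$, the finitely many negligible quantities below are all $O(r/B)$. Let $\varphi$ be a function with Lipschitz constant $\prec r$. By interpolation, $\varphi$ is uniformly negligible if it is negligible in $L^2$, or if $\xi\varphi$ is uniformly negligible. We assume $\alpha s/4\ge J+5$. The choices of $J$ and $\kappa$ do not depend on $\alpha$, $s$ or $M$.

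\subsection{Along the edge}

\begin{prop}\label{cyl}
There is $\beta_1>0$ such that for $\delta(y_0)\le r\le r_0$ there is a vector $\bd_r$ with
\[
X(\xi,y)=X(\xi,y_0)+(y-y_0)\bd_r+O(r^{3+\beta_1})\qquad\text{on }Q_r(y_0).
\]
\end{prop}

\begin{proof}
We first prove, with $\beta_0=\kappa/2$ and some number $m_r$, that on $Q_r(y_0)$
\begin{equation}\label{mixed}
X(\xi,y)=X(\xi,y_0)+(y-y_0)(\bd_r+m_r\xi e_1)+O(r^{3+\beta_0}).
\end{equation}

\emph{Step 1 -- Linearization.} Let $\Psi$ be the graph map at time $t_1$. On $\Omega^0(t)$ define $Z$, $v$ and $\pi$ by
\[
\mathrm{id}+Z=\Phi_t\circ\Phi_{t_1}^{-1}\circ\Psi\circ(\Phi_t^0)^{-1},\qquad(v,\pi)=(u,p)\circ(\mathrm{id}+Z)-(u^0,p^0).
\]
By Lemma \ref{comp}, $Z,\nabla Z,v,\nabla v,\pi\prec r$ for $|x|\le B^4$. By construction,
\begin{equation}\label{Zeq}
(\p_t+u^0\cdot\nabla)Z=v .
\end{equation}
Pull the Stokes system for $(u,p)$ back by $\mathrm{id}+Z$ and expand. We find
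\begin{equation}\label{lin}
\int_{\Omega^0}\big(S(v,\pi)+G[\nabla Z]\big):\nabla\phi=\Lambda(\phi),\qquad\dv v=H[\nabla Z]+H' .
\end{equation}
Here $G$ and $H$ are linear in $\nabla Z$. Their coefficients are linear in $(\nabla u^0,p^0)$, so they are $O(1/\delta)$ and invariant along $\bd$. The remainders $\Lambda$ and $H'$ contain the force and the quadratic terms, and are $\prec r^{9/7}$.

\emph{Step 2 -- Axial differences.} Let $\Delta$ be the difference operator with step $\tau\bd$, where $|\tau|\le B$. It commutes with \eqref{Zeq} and \eqref{lin}. Put $Z_j=\Delta^jZ$ and $v_j=\Delta^jv$. Let $\|\varphi\|_*$ be the $L^2$ norm of $e^{-|x|/B^2}\varphi$ over $|x|\le(B\log B)^2$. Terms arising at the boundary of this ball are smaller than $r$ times any power of $1/B$, and we omit them.

Apply \eqref{cacc} on cubes of side comparable to $B^2$ and sum. Since $\|v_j\|_*\ls B\|\nabla v_{j-1}\|_*$, we get for $1\le j\le J$
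\[
\|\nabla v_j\|_*\le C\delta^{-1}\|\nabla Z_j\|_*+CB^{-1}\|\nabla v_{j-1}\|_*+r^{5/4}.
\]
On the ball, $|u^0|\ls B\log B$. So the gradient of \eqref{Zeq} gives
\[
\frac d{dt}\|\nabla Z_j\|_*\le\|\nabla v_j\|_*+C\big(\delta^{-1}+B^{-1}\log B\big)\|\nabla Z_j\|_* .
\]
The constants do not depend on $j$. Let $\mathcal Z=\sum_{j=1}^JB^{j/2}\|\nabla Z_j\|_*$. When we sum the first inequality with these weights, the terms with $v_{j-1}$ are absorbed, except the one with $v_0$. Thus
\[
\mathcal Z'\le C\big(\delta^{-1}+B^{-1}\log B\big)\mathcal Z+CB^Cr .
\]

If $t_1>0$, Lemma \ref{comp}(a) with $\rho\gtrsim B$ gives $\|\nabla Z_j(t_1)\|_*\prec rB^{-j}$. If $t_1=0$, then \eqref{Xin}, (I1) and $\delta_0\ls Br$ give $\|\nabla Z_j(0)\|_*\prec r^2$ for $j\ge1$. In both cases $\mathcal Z(t_1)\prec r$. Now \eqref{logB} and $t_2-t_1\le B$ give $\mathcal Z(t_2)\prec r$, with an exponent independent of $J$. Hence at time $t_2$ the function $\nabla Z_J$ is negligible in $L^2$ for $|x|\ls B^2$. It follows that $Z_{J+1}$ is uniformly negligible there.

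\emph{Step 3 -- Polynomial approximation.} By Step 2, $\Delta^{J+1}N$ is negligible. Setting $\xi=0$ in \eqref{offset}, we see that the same is true of $\Delta^{J+1}\tilde e$, and then of $\Delta^{J+1}\tilde h$. This holds for all steps $|\tau|\le B$. Measure $y$ from $y(t_2)$. By Whitney's theorem (A5),
\[
X(\xi,y)=\sum_{j\le J}X_j(\xi)y^j+O(r/B)\qquad\text{for }|\xi|\ls1,\ |y|\le B .
\]
On the same set, Lemma \ref{geom}(a) gives both
\[
X=X^{y(t_2)}+O(rB^{3/2})\quad\text{and}\quad X=X(0,y)+2\delta(y)\xi e_1+\xi^2\ba(0)+O(rB^{1/2}).
\]
Apply the coefficient functionals of (A5). The first relation gives $X_j=O(rB^{3/2-j})$ for $j\ge2$. The second shows that $X_1$ is a constant vector plus a multiple of $\xi e_1$, up to $O(rB^{-1/2})$. So \eqref{mixed} holds on $Q_C$ with error $O(rB^{-1/2})$, which is $O(r^{3+\kappa/2})$ in the original units.

\emph{Step 4 -- The mixed term.} We return to the original units. By \eqref{mixed}, $|m_r-m_{2r}|\ls r^{\beta_0}$. Take $\xi=r^{1+\beta_0/3}$ and $y=y_0\pm r^2$. The two walls do not cross, so
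\[
0\le h(\xi,y)-h(-\xi,y)\le C\big(\delta(y_0)\xi+\xi^3\big)\pm2m_r\xi r^2+Cr^{3+\beta_0}.
\]
Thus $|m_r|\ls\delta(y_0)r^{-2}+r^{2\beta_0/3}$. Use this at radius $r^{1/3}$ and sum the dyadic increments down to $r$. Since $\delta(y_0)\le r$, we get $|m_r|\ls r^{\beta_0/5}$. The proposition follows with $\beta_1=\beta_0/5$.
\end{proof}

\subsection{Across the edge}

\begin{prop}\label{cubic}
There is $\beta_2\in(0,1)$ such that for $\delta(y_0)\le r\le r_0$ the map $X$ is within $Cr^{3+\beta_2}$ of a cubic on $Q_r(y_0)$.
\end{prop}

\begin{proof}
Put $\ell=B^J$. We take $\kappa$ so small, in terms of $J$ and $\beta_1$, that every error of the form $\ell^Cr^{1+\beta_1/2}$ below is at most $r/\ell$.

Let $\bc(\xi,t)$ be the material curve that equals $X(\xi,y(t_1),t_1)$ at time $t_1$. Let $\bc^0=X^0(\xi,0,t)$. For $|\xi|\ls B^2$, Lemma \ref{comp} shows that $\bc-\bc^0$ and its first derivatives in $\xi$ and $t$ are $\prec r$. Put $N=\det(\bc^0_\xi,\bd,\bc-\bc^0)$. Since $\p_t\bc^0_\xi=K$,
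\begin{equation}\label{Ndot}
\p_tN=\det(K,\bd,\bc-\bc^0)+\det(\bc^0_\xi,\bd,\p_t\bc-\p_t\bc^0).
\end{equation}
In Steps 1 and 2 we fix $t\in[t_1,t_2]$ and show that $\p_tN$ is nearly a polynomial in $\xi$.

\emph{Step 1 -- Reduction to the plane.} By Proposition \ref{cyl}, in the ball $|x|\ls\ell$ the surface is within $\ell^Cr^{1+\beta_1}$ of a cylinder with some axis $\bd_t$. Comparing with Lemma \ref{geom}(a) over lengths $B^2$, we get $\bd_t-\bd(y)\prec r$ for every $y$ in this ball. In particular $\bd_t-\bd\prec r$.

Let $(u^1,p^1)$ be the model flow, plus a constant, outside the parabolic cylinder $\bc^0(\cdot,t)+\mathbb R\bd_t$ that equals $\p_t\bc^0$ on the boundary. As in Lemma \ref{comp}, $\Gamma$ is a normal graph over this cylinder, with height $O(\ell^Cr)$ in $C^4$. Likewise $\nabla(u-u^1)$ and $p-p^1$ are $O(\ell^Cr)$. By interpolation, the height is invariant along $\bd_t$ up to $\ell^Cr^{1+\beta_1/2}$ in $C^2$.

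Let $\Psi$ be the graph map, and put $(v,\pi)=(u-u^1,p-p^1)\circ\Psi$. Up to errors $O(r/\ell)$, this pair solves the homogeneous Stokes equations. Its traction is minus the traction of $(u^1,p^1)$ on $\Gamma$, which is invariant along the axis up to $O(r/\ell)$. So, for axial differences $\Delta$ of step $O(B^4)$, the pair $\Delta(v,\pi)$ solves \eqref{weak} with $\mathcal D=O(r/\ell)$.

The flow $u^y$ is invariant along $\bd(y)$, and $u^1$ is invariant along $\bd_t$. So \eqref{point} gives $\bd_t\cdot\nabla v\prec r$, and hence $\Delta v\prec r$, on the whole ball. By \eqref{cacc}, $E(\Delta v,\Delta\pi;\ell)\prec r\ell^{1/2}$. Proposition \ref{camp} with $\gamma=\frac14$ now gives
\[
E(\Delta v,\Delta\pi;CB^4)\prec r\ell^{-1/4},
\]
which is negligible.

Therefore, for $|x|\ls B^4$ and up to negligible errors in $L^2$, the functions $\nabla v$ and $\pi$ do not depend on the axial coordinate $y'$. In particular $\p_{y'}v$ equals its average over a unit axial segment. That average is a unit difference of $v$, which is constant by Poincar\'e's inequality. So
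\[
v=v^\flat(z)+y'\mathbf m,\qquad\pi=\pi^\flat(z),
\]
for a constant vector $\mathbf m\prec r$. The errors are negligible in $H^1\times L^2$, and the error in $v$ is also uniformly negligible.

\emph{Step 2 -- The planar identity.} Project along $\bd_t$ onto $\mathbb C$. Let $w$, $k$, $Z$ and $Z^\bullet$ be the projections of $\bc^0$, $K$, $\bc-\bc^0$ and $\p_t(\bc-\bc^0)$. Replacing $\bd$ by $\bd_t$ in \eqref{Ndot} costs $\prec r^2$. So, up to a constant factor comparable to one, $\p_tN$ is
\[
\im(\bar kZ+\overline{w'}Z^\bullet).
\]
Put $n=\im(\overline{w'}Z)$ and $\mathsf a=\re(k/w')$. The function $\mathcal A^1$ of the model flow vanishes on the parabola, and $\p_z\mathcal A^1=\mathsf a$ there by \eqref{airy}. Hence, up to $\prec r^2$ in $C^1$,
\[
\mathcal A^1(w+Z)=\mathsf a\big(Z-\bar Zw'/\overline{w'}\big)=2i\mathsf an/\overline{w'} .
\]

Test the equation for $(v,\pi)$ with a planar field times a bump function of $y'$. The terms containing the derivative of the bump integrate to a negligible amount. So the planar part of $v^\flat$ solves the planar Stokes problem, with constant divergence, up to negligible data. Remove the divergence by adding a real multiple of $z$ and a constant pressure, a combination with zero stress. Remove the negligible data by the energy estimate on a square of side $CB^4$.

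We are left with an exact solution on the image of the half-disc $|\zeta|<B^2$, of size $\prec r$ in $H^1\times L^2$. Let $\mathcal P,\mathcal A,G_1,G_2$ be its associated functions. By \eqref{airy} we can normalize $\mathcal P$ so that the traction condition reads $\mathcal A=-2i\mathsf an/\overline{w'}$ on the real axis. Then \eqref{reflect} becomes
\begin{equation}\label{key}
\re(G_1+G_2)=0,\qquad\im(G_1-G_2)=-4\mathsf an .
\end{equation}

Along $\bc^0$, both $z$ and $y'$ are quadratic in $\xi$. Since $\p_t\bc=u(\bc)$, we have, modulo quadratic polynomials and errors negligible in $L^2(d\xi)$,
\[
Z^\bullet=u^1(w+Z)-u^1(w)+\mathcal P-\mathcal A=\frac{kZ}{w'}-\mathcal A^1(w+Z)+\mathcal P-\mathcal A=\frac{kZ}{w'}+\mathcal P .
\]
So, modulo polynomials of degree three and negligible errors,
\[
\im(\bar kZ+\overline{w'}Z^\bullet)=2\mathsf an+\im G_1=\tfrac12\im(G_1+G_2).
\]
By the first equation in \eqref{key} and the Schwarz reflection principle, $G_1+G_2$ is holomorphic in the full disc $|\zeta|<B^2$. It is $\prec r$ in the disc of half that radius. Its Taylor remainder of order $J$ is therefore negligible for $|\xi|\ls B$. Thus on this range $\p_tN$ is a polynomial of degree at most $J$, up to an error negligible in $L^2$.

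\emph{Step 3 -- Integration in time.} If $t_1>0$, Lemma \ref{geom}(c) gives $\p_\xi^{J+1}N(\cdot,t_1)\prec rB^{-J}$ for $|\xi|\ls B$. If $t_1=0$, then $N(\cdot,0)$ is a polynomial of degree four up to a negligible error. Integrate from $t_1$ to $t_2$. On any interval of length $2B^{1/2}$ in this range, $N(\cdot,t_2)$ is a polynomial of degree at most $J$ plus a uniformly negligible error.

In the parameters of \eqref{offset}, the curve $\bc^0$ is a straight line. By Proposition \ref{cyl}, the values of $(\tilde h,\tilde e)$ on it differ from those on $y=y(t_2)$ by an affine function of $\xi$ and a negligible error. So for $|\xi|\le B^{1/2}$ the function $\xi\tilde h(\xi,y(t_2))$ is a polynomial up to a negligible error. Setting $\xi=0$ shows that the constant term is negligible, and we may divide by $\xi$.

Thus on $|\xi|\le B^{1/2}$ the function $h(\cdot,y(t_2))$ is within $O(r/B)$ of a polynomial of degree at most $J$. By Lemma \ref{geom}(a) it is also within $O(rB^{3/2})$ of a quadratic. By (A5), the coefficients of degree $j\ge4$ are $O(rB^{(3-j)/2})$. Together with Proposition \ref{cyl}, this shows that $X$ is within $O(rB^{-1/2})$ of a cubic on $Q_C$. The result follows with $\beta_2=\kappa/2$.
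\end{proof}

\subsection{The low-order bound}

We now fix $\alpha=\beta_2/8$. We then fix $s\ge100/\alpha^2$, large enough for the three preceding propositions, and $M$ as in Proposition \ref{high}.

\begin{prop}\label{low}
The inequality in (B2) holds with $\ep_0/2$ in place of $\ep_0$.
\end{prop}

\begin{proof}
Let $\omega(r)$ be the uniform distance on $Q_r(y_0)$ from $X$ to the space of cubics. For $r\le\delta_0^{1/2}$ we use Proposition \ref{cubic}. For $\delta_0^{1/2}\le r\le r_1$, \eqref{froz} with $t'=0$ gives $\omega(r)\ls\delta_0r^{2-\epsilon}$. For $r\ge r_1$ we use $|X-\Xin|\ls\delta_0$, which follows from $|\Phi_t-\mathrm{id}|\ls\delta_0$. In all cases
\[
\omega(r)\ls\delta_0^{2\alpha}r^{3+4\alpha}\qquad\text{for }\delta:=\delta(y_0)\le r\le r_0 .
\]
Sum the differences of the best cubics at dyadic radii. We find that the best cubic $P$ on $Q_\delta(y_0)$ satisfies $|X-P|\ls\delta_0^{2\alpha}r^{3+4\alpha}$ on $Q_r(y_0)$ for all these $r$.

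Scale $Q_\delta$ to the unit box, and divide $X-P$ by $\delta^2$. The result is $O(\delta_0^{2\alpha}\delta^{1+4\alpha})$ uniformly. By Lemma \ref{geom}(c) it is bounded in $C^k$ for some $k\ge3/\alpha$. Interpolation bounds its $C^3$ norm by $C\delta_0^{3\alpha/2}\delta^{1+\alpha}$. Hence $|P-P_{y_0}|\ls\delta_0^{3\alpha/2}r^{3+\alpha}$ on $Q_r(y_0)$ for $r\ge\delta$. Since $\ep_0=\delta_0^\alpha$, the claim follows for small $\delta_0$.
\end{proof}

\section{Blow-up: proof of Theorem \ref{main}}\label{sec_proof}

\begin{lem}\label{data}
There are smooth data satisfying (I1)--(I3) for which $\Gamma_0$ is a graph and $\|u_0\|_{L^\infty}+\|u_0\|_{H^1}\le C\theta$, with $C$ independent of $\theta$.
\end{lem}

\begin{proof}
We work in the domain bounded by $\Xin$. There is a linear operator $\mathcal B$ with $\dv\mathcal BH=H$, $\mathcal BH=0$ on $\Sigma_b$, and $\|\mathcal BH\|_{L^\infty}\ls\|\rho^2H\|_{L^\infty}$. It obeys the corresponding bounds in scaled H\"older norms of every order. To construct it, split $H$ by a partition of unity subordinate to the cells. Each cell is joined to $\Gamma$ by a chain of boundedly many cells of comparable size. Solve the divergence equation along this chain by Bogovskii's formula, letting the flux leave through $\Gamma$. Near the bottom, first integrate in $x_3$ from $\Sigma_b$ and cut off.

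Given $f_0$, let $(u_0,p_0)$ solve the Stokes problem with force $f_0+ge_3$. Consider the map
\[
f_0\mapsto f_*+\mathcal B\tr(\nabla u_0)^2\qquad\text{on the ball }\|f_0-f_*\|_{L^\infty}\le\theta^{7/4}.
\]
By \eqref{Ksign} and Corollary \ref{vel}, its values are within $C\theta^2$ of $f_*$, and its Lipschitz constant is at most $C\theta$. So it has a fixed point for small $\theta$. Local elliptic estimates then give $|\nabla^ju_0|\le C_j\rho^{1-2j}$ and $|\nabla^jf_0|\le C_j\rho^{-2j}$ for $j\ge1$.

The field $u_0$ is divergence free, vanishes on $\Sigma_b$, and has no tangential stress on the surface. Since $\dv f_0=\tr(\nabla u_0)^2$ and $f_0=0$ on $\Sigma_b$, the function $p_0$ solves the mixed Poisson problem for the initial pressure. So $f_0$ is the initial acceleration. Conditions (I1) and (I3) hold. So does (I2), because $\|\rho^{-2}\|_{L^2}^2\ls\log(1/\delta_0)$.

This datum may fail the higher compatibility conditions. We therefore let it evolve for a very short time, after which it is a smooth datum by (A1). The acceleration is continuous in $H^1$ at $t=0$, by (A1). Step 2 of Proposition \ref{high}, applied on a short interval, shows that in the transported charts all tangential derivatives of $Y$ and $V$ are continuous in $W^{2,q}$ and $W^{2-2/q,q}$ respectively. So the strict inequalities in (I1)--(I3) and the graph property persist.
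\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Choose $r_0$ and then $\theta$ small in terms of $\ep$. Take a neighborhood of the datum of Lemma \ref{data} on which (I1)--(I3), the graph property and the smallness in the theorem all hold. For a datum in this neighborhood, (B1)--(B3) hold strictly at $t=0$. Let $T$ be the supremum of the times up to which the smooth solution exists and satisfies them. By Lemma \ref{frozen}, $T\ls\delta_0$.

Suppose $\dm$ were bounded below on $[0,T)$. By Lemma \ref{geom}(b),(d), the surface would stay uniformly embedded and bounded in $C^3$. By Corollary \ref{vel}, $u$ would stay bounded in $W^{2,q}$. The solution would then extend past $T$ by (A1). So would (B1)--(B3), by Propositions \ref{accel}, \ref{high} and \ref{low}. This contradicts the definition of $T$. Hence $\inf\dm=0$, and Lemma \ref{frozen} gives
\[
\dm(t)\approx T-t .
\]

The upper bounds in (1) follow from Corollary \ref{vel} and Lemma \ref{geom}(b). For the lower bounds, take $y$ with $\delta(y)=\dm$. The cylinder $X^y$ has curvature comparable to $\dm^{-2}$ at its tip. In \eqref{model}, the pressure is $-2\re(k/w')$ and the axial vorticity is $\pm2\im(k/w')$. By \eqref{Ksign}, at $\xi=\dm$ the number $k/w'$ equals $-\theta(1+i)/(2\dm)$ up to a relative error below $\frac1{10}$. Now \eqref{point} gives (1). In particular $T$ is the lifespan.

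The velocity and $\p_tX$ are bounded, so $\Gamma(t)$ and $X(\cdot,t)$ converge uniformly. Lemma \ref{geom}(d) gives $h(\xi,y,T)-h(-\xi,y,T)\ge c_0\xi^3$ for $\xi\ge0$. Away from the edge, $\Gamma(T)$ is $C^1$ close to an embedded surface that does not depend on $\delta_0$. So there is no self-contact.

Let $\mathcal S$ be the set of points $X(0,y_*,T)$ with $\liminf_{t\to T}\delta(y_*,t)=0$. The inequality $\delta(y')\le2\delta(y)+|y-y'|$ shows that $\mathcal S$ is nonempty and compact, and that $\rho$ is bounded below away from it. Hence $\nabla u$, $p$ and $\mathrm{II}$ are bounded there.

Apply \eqref{dlaw} to an edge path that starts where $\sigma=1$. This gives $0.9\,\theta T\le(1+o(1))\delta_0$. On an edge path that starts where $\sigma=2$ we then have
\[
\delta\ge2\delta_0-1.1\,\theta T-o(\delta_0)\ge\delta_0/2 .
\]
Edge paths move by $O(\delta_0)$. So $\mathcal S$ lies within $O(\delta_0)$ of a segment of length $\ep/4$, which proves (2).

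Finally let $x_*=X(0,y_*,T)\in\mathcal S$. Follow edge paths backward from $(y_*,t')$, along times $t'\to T$ with $\delta(y_*,t')\to0$. Lemmas \ref{frozen} and \ref{geom}(a) give $\delta(y_*,t)\approx T-t$. Every limit point $P$ of the cubics $P_{y_*}(\cdot,t)$ satisfies $|X(\cdot,T)-P|\le\ep_0r^{3+\alpha}$ on $Q_r(y_*)$ for all $r\le r_0$. So $P$ is unique, and the cubics converge. The coefficient of $\xi$ in $P$ is zero, and that of $\xi^3$ is $c_*e_1$ with $c_*=c_0+O(\ep_0)>0$. This is the cusp in (3). The convergence of the dilated surfaces follows from Lemma \ref{geom}(b), with $x(t)=X(0,y_*,t)$ and $\delta(t)=\delta(y_*,t)$.
\end{proof}

\appendix
\section{Analytic tools}\label{app}

We list the standard results used above.

\medskip\noindent{\bf (A1) Local theory} \cite{So,Ab,Be,Wu}. Let $\Gamma_0$ be smooth and embedded. Let $u_0$ be smooth and divergence free, with $u_0=0$ on $\Sigma_b$ and no tangential stress on $\Gamma_0$. Then \eqref{NS} has a unique local solution of class $W^{2,1}_q$ in Lagrangian coordinates. It continues as long as $u$ is bounded in $W^{2,q}$ and the surface stays uniformly embedded, bounded in $C^3$, and away from the bottom. By parabolic regularity it is smooth for $t>0$, and up to $t=0$ for a smooth datum. If only the next compatibility condition holds, namely $f(0)=0$ on $\Sigma_b$, then $f\circ\Phi_t$ is continuous in $H^1$ at $t=0$.

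\medskip\noindent{\bf (A2) John domains} \cite{ADM,DRS}. On a bounded John domain, the Korn and Sobolev--Poincar\'e inequalities hold. Every $H\in L^2$ with mean zero is the divergence of some $\phi\in H^1_0$ with $\|\nabla\phi\|_{L^2}\le C\|H\|_{L^2}$. In scale-invariant form, the constants depend only on the John constant.

\medskip\noindent{\bf (A3) Local Stokes estimates} \cite{ADN}. Consider a unit ball, or a unit boundary neighborhood of a $C^3$ domain. Suppose $\dv S(v,\pi)=F$ and $\dv v=0$ there, with traction $\mathbf t$ or with $v=0$ on the boundary. Then on a smaller neighborhood
\[
\|\nabla v\|_{W^{1,q}}+\|\pi\|_{W^{1,q}}\ls\|F\|_{L^q}+\|\mathbf t\|_{C^1}+\|\nabla v\|_{L^2}+\|\pi\|_{L^2}.
\]
The corresponding Schauder estimates hold on smooth domains.

\medskip\noindent{\bf (A4) Maximal regularity} \cite{So,SS}. On a bounded $C^3$ domain and a bounded time interval, suppose $\p_tv-\dv S(v,\pi)=F$ and $\dv v=H$, with $S(v,\pi)\nu=\mathbf t$ on the boundary. Then
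\[
\|v\|_{W^{2,1}_q}+\|\pi\|_{L^qW^{1,q}}\ls\|v(0)\|_{W^{2-2/q,q}}+\|F\|_{L^q}+\|H\|_{L^qW^{1,q}\cap W^{1,q}_tW^{-1,q}}+\|\mathbf t\|_{L^qW^{1,q}\cap H^{1/2,q}_tL^q}.
\]
Here $\mathbf t$ is extended to the interior, and $W^{2,1}_q=L^qW^{2,q}\cap W^{1,q}_tL^q$.

\medskip\noindent{\bf (A5) Polynomials} \cite{Wh}. If all differences of order $J+1$ of a continuous function on an interval are at most $A$ in size, then the function is within $C_JA$ of a polynomial of degree at most $J$. By scaling, there are linear functionals on $C([-B,B])$, of norm at most $C_JB^{-j}$, that return the $j$th coefficient of every such polynomial.

\begin{thebibliography}{99}
\bibitem{Ab} H. Abels, The initial-value problem for the Navier--Stokes equations with a free surface in $L^q$-Sobolev spaces, Adv. Differential Equations 10 (2005).
\bibitem{ADM} G. Acosta, R. Dur\'an, M. Muschietti, Solutions of the divergence operator on John domains, Adv. Math. 206 (2006).
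\bibitem{ADN} S. Agmon, A. Douglis, L. Nirenberg, Estimates near the boundary for solutions of elliptic partial differential equations satisfying general boundary conditions II, Comm. Pure Appl. Math. 17 (1964).
\bibitem{Be} J. T. Beale, The initial value problem for the Navier--Stokes equations with a free surface, Comm. Pure Appl. Math. 34 (1981).
\bibitem{BEF} R. Brand\~ao, J. Eggers, M. Fontelos, Local cusp solutions of viscous flow, J. Fluid Mech. 1029 (2026), A44.
\bibitem{CCFGG} A. Castro, D. C\'ordoba, C. Fefferman, F. Gancedo, J. G\'omez-Serrano, Splash singularities for the free boundary Navier--Stokes equations, arXiv:1504.02775.
\bibitem{CS} D. Coutand, S. Shkoller, On the splash singularity for the free-surface of a Navier--Stokes fluid, arXiv:1505.01929.
\bibitem{CrS} D. Crowdy, M. Siegel, Exact solutions for the evolution of a bubble in Stokes flow: a Cauchy transform approach, SIAM J. Appl. Math. 65 (2005).
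\bibitem{CHK} L. Cummings, S. Howison, J. King, Conserved quantities in Stokes flow with free surfaces, Phys. Fluids 9 (1997).
\bibitem{DRS} L. Diening, M. R\r{u}\v{z}i\v{c}ka, K. Schumacher, A decomposition technique for John domains, Ann. Acad. Sci. Fenn. Math. 35 (2010).
\bibitem{EF} J. Eggers, M. Fontelos, Cusps in interfacial problems, arXiv:0910.3499.
\bibitem{GM} M. Giaquinta, G. Modica, Nonlinear systems of the type of the stationary Navier--Stokes system, J. Reine Angew. Math. 330 (1982).
\bibitem{GG} Y. Giga, Z. Gu, On existence of a collapsed bubble with surface tension in viscous incompressible fluid, arXiv:2606.31266.
\bibitem{GT} Y. Guo, I. Tice, Decay of viscous surface waves without surface tension, arXiv preprint, November 2010.
\bibitem{Ha} Y. Hataya, Decaying solution of a Navier--Stokes flow without surface tension, J. Math. Kyoto Univ. 49 (2009).
\bibitem{Ho} D. Hoff, Global solutions of the Navier--Stokes equations for multidimensional compressible flow with discontinuous initial data, J. Differential Equations 120 (1995).
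\bibitem{HR} S. Howison, S. Richardson, Cusp development in free boundaries, and two-dimensional slow viscous flows, European J. Appl. Math. 6 (1995).
\bibitem{JM} J.-T. Jeong, H. K. Moffatt, Free-surface cusps associated with flow at low Reynolds number, J. Fluid Mech. 241 (1992).
\bibitem{LR} Z. Lei, X. Ren, A simplified proof of finite-time blowup of Navier--Stokes with smooth forcing, arXiv:2611.41379.
\bibitem{LY} T. Luo, S. Yang, Cavity collapse and kinetic energy concentration in three-dimensional free-boundary Euler flow, arXiv:2610.23605.
\bibitem{Mu} N. I. Muskhelishvili, Some Basic Problems of the Mathematical Theory of Elasticity, Noordhoff, 1953.
\bibitem{SS} Y. Shibata, S. Shimizu, On the $L_p$-$L_q$ maximal regularity of the Neumann problem for the Stokes equations in a bounded domain, J. Reine Angew. Math. 615 (2008).
\bibitem{Si} L. Simon, Schauder estimates by scaling, Calc. Var. Partial Differential Equations 5 (1997).
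\bibitem{So} V. A. Solonnikov, On the transient motion of an isolated volume of viscous incompressible fluid, Math. USSR Izv. 31 (1988).
\bibitem{Sy} D. Sylvester, Large time existence of small viscous surface waves without surface tension, Comm. Partial Differential Equations 15 (1990).
\bibitem{TT} A. Tani, N. Tanaka, Large-time existence of surface waves in incompressible viscous fluids with or without surface tension, Arch. Rational Mech. Anal. 130 (1995).
\bibitem{Wa} Y. Wang, Anisotropic decay and global well-posedness of viscous surface waves without surface tension, Adv. Math. 374 (2020).
\bibitem{Wh} H. Whitney, On functions with bounded $n$th differences, J. Math. Pures Appl. 36 (1957).
\bibitem{Wu} L. Wu, Well-posedness and decay of the viscous surface wave, SIAM J. Math. Anal. 46 (2014).
\bibitem{Za} E. I. Zababakhin, The collapse of bubbles in a viscous liquid, J. Appl. Math. Mech. 24 (1960).
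\end{thebibliography}

\end{document}
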